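\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{Exponential mixing for frame flows and\\ semisimple extensions of hyperbolic flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an ergodic extension of a contact Anosov flow by a compact semisimple Lie group mixes exponentially with respect to volume, provided its dynamical connection has no flat factor. No pinching, bunching or smoothness of the invariant foliations is assumed. In particular, the frame flow of a closed negatively curved manifold of dimension $n\ge5$, $n\ne8$, mixes exponentially whenever it is ergodic, which is automatic for odd $n\ne7$. For an ergodic semisimple extension of any hyperbolic flow, with any Gibbs measure, we show that the correlations of H\"older functions differ from those of their fibre averages by $O(e^{-ct^{1/4}})$. Both results strengthen the rapid mixing theorems of Pollicott--Zhang and Ceki\'c--Lefeuvre.
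\end{abstract}

\tableofcontents

\section{Introduction}

The statistical theory of hyperbolic flows goes back to Sinai, Ruelle and Bowen. For geodesic flows in negative curvature the rate of mixing of volume is known to be exponential. Dolgopyat \cite{Dol98} proved this when the stable and unstable foliations are $C^1$, and Liverani \cite{Liv} proved it for all contact Anosov flows.

Less is known about compact group extensions, the basic example being the frame flow. Their ergodic theory was developed by Brin \cite{Bri}, and rates of mixing for extensions of hyperbolic maps were obtained by Dolgopyat \cite{Dol02}. For flows, Pollicott and Zhang \cite{PZ} and Ceki\'c and Lefeuvre \cite{CL} showed that correlations of smooth functions decay faster than any polynomial. In this article we obtain an exponential rate for a class of extensions containing most ergodic frame flows, and a stretched exponential estimate for all ergodic semisimple extensions.

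We first fix the setting. Let $M$ be a closed connected manifold and $g_t:\Lambda\to\Lambda\subset M$ a $C^\infty$ hyperbolic flow, that is, the restriction of a flow to a basic set which is not a single orbit. Let $\mu$ be the Gibbs measure of a H\"older potential. Throughout, $G$ is a compact connected \emph{semisimple} Lie group and $\varrho:\widehat M\to M$ is a smooth principal $G$-bundle. We consider a $C^\infty$ flow $f_t$ on $\widehat M$ which covers $g_t$ and commutes with the right action of $G$. It preserves the local product $\widehat\mu$ of $\mu$ and Haar measure.

\begin{Definition}
The \emph{correlation function} of $E,F:\widehat M\to\mathbb C$ is
\[
\rho_{E,F}(t)=\int E\circ f_t\cdot\overline F\,d\widehat\mu-\int E\,d\widehat\mu\int\overline F\,d\widehat\mu .
\]
We write $E_0$ for the average of $E$ over the fibres, so that $\rho_{E_0,F_0}$ is a correlation function of $g_t$.
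\end{Definition}

When $g_t$ is Anosov, the stable, unstable and flow directions of $f_t$ span the horizontal distribution of a H\"older connection on $\widehat M$, the \emph{dynamical connection}.

\begin{Definition}
We say that $f_t$ has a \emph{flat factor} if, on the vector bundle associated to some non-trivial irreducible representation of $G$, the dynamical connection is $C^1$ and has zero curvature.
\end{Definition}

\begin{Theorem}\label{thm1}
Let $g_t$ be a contact Anosov flow and $\mu$ the normalized contact volume. Assume that $f_t$ is ergodic and has no flat factor. Then for every $\gamma\in(0,1]$ there are $C,c>0$ such that
\[
|\rho_{E,F}(t)|\le Ce^{-ct}\|E\|_{C^\gamma}\|F\|_{C^\gamma}\qquad\text{for all }E,F\in C^\gamma(\widehat M),\ t>0.
\]
\end{Theorem}

Recall that the Brin group consists of the holonomies around closed chains of stable and unstable leaves, and that its density implies ergodicity \cite{Bri}. Both hypotheses on $f_t$ hold if the holonomies around null-homotopic chains are already dense in $G$, since these act trivially in a flat factor.

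Our second result needs only ergodicity.

\begin{Theorem}\label{thm2}
Let $g_t$ be any hyperbolic flow and $\mu$ any Gibbs measure. Assume that $f_t$ is ergodic. Then for every $\gamma\in(0,1]$ there are $C,c>0$ such that
\[
|\rho_{E,F}(t)-\rho_{E_0,F_0}(t)|\le Ce^{-ct^{1/4}}\|E\|_{C^\gamma}\|F\|_{C^\gamma}\qquad\text{for all }E,F\in C^\gamma(\widehat M),\ t>0.
\]
\end{Theorem}

Theorem 1 of \cite{PZ} gives rapid mixing when the Brin group is dense, under a standing hypothesis which makes $g_t$ rapidly mixing. Theorem \ref{thm2} contains it. It also shows that any decay slower than $e^{-ct^{1/4}}$ comes from the base flow.

We turn to the principal example. Let $V$ be a closed connected oriented manifold of negative curvature and dimension $n\ge4$. Its frame flow is an $SO(n-1)$-extension of the geodesic flow on $M=T^1V$. It is ergodic for volume if $n$ is odd and $n\ne7$ \cite{BrG}, and under pinching conditions in the other dimensions \cite{CLMS}. The recent preprint \cite{ZZ} shows that strict $1/4$-pinching always suffices.

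\begin{Theorem}\label{thm3}
If $n\ge5$, $n\ne8$, and the frame flow is ergodic with respect to volume, then it mixes exponentially for H\"older functions. In particular, this holds for every negatively curved metric when $n\ge5$ is odd and $n\neq7$.
\end{Theorem}

Exponential mixing of frame flows is known in constant curvature, including for convex cocompact manifolds \cite{SW}. In variable curvature the closest result is due to Siddiqi \cite{Sid}. He treats a class of Gibbs measures, but assumes $C^1$ stable and unstable foliations (for frame flows, $1/4$-pinching) and local accessibility. Without such assumptions, the best rate we know of in the literature is the superpolynomial rate of \cite{PZ,CL}.

Some cases remain open. For $n=4,8$ we have not excluded a flat factor; if there is one, our bound is the rate $e^{-ct^{1/4}}$ of Theorem \ref{thm2}. Flat factors lead to spectral gap questions for dense subgroups of $G$, as in \cite{Nau}. We do not treat $n=3$, where $G$ is abelian, nor the equidistribution of holonomies of closed orbits.

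The proofs have the following steps.
\begin{enumerate}
\item As in \cite{PZ}, we pass to a symbolic model and to transfer operators twisted by a representation $\pi$ and a frequency $b$. We bound these by a bilinear form between functions of the past and functions of the future (\S\ref{sec-transfer}).
\item Commutators remove the dependence on $b$. Varj\'u's theorem \cite{Var} then bounds the form, which gives Theorem \ref{thm2} (\S\ref{sec-general}).
\item For Theorem \ref{thm1} the form must decay polynomially. When $b$ dominates $\pi$ this comes from the contact form, as in \cite{Liv}. Otherwise we use the flattening method of Bourgain and Gamburd \cite{BG,BdS,HdS}, which requires that the holonomy does not concentrate near subgroups (\S\ref{sec-poly}).
\item The main new point is this non-concentration, for a holonomy which is only H\"older (\S\ref{sec-nc}). If it fails, interpolation produces a polynomial section which is nearly parallel on a large set. A porosity argument excludes this if the connection is rough, and curvature excludes it if the connection is smooth.
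\end{enumerate}
The division into rough and smooth cases is inspired by the templates of Tsujii and Zhang \cite{TZ} in dimension three, and the interpolation by Journ\'e's lemma \cite{Jou}. Commutators were used for group extensions in \cite{Dol02}. Non-concentration has been combined with sum-product estimates in hyperbolic dynamics by Bourgain and Dyatlov \cite{BD} and by Leclerc \cite{Lec}.

In \S\ref{sec-prelim} we collect facts on groups and polynomials. In \S\ref{sec-geom} we describe the dynamical connection and deduce Theorem \ref{thm3} from Theorem \ref{thm1}. The symbolic model is in \S\ref{sec-symb}. In \S\ref{sec-mix} we prove Theorems \ref{thm1} and \ref{thm2}, leaving the non-concentration estimate to \S\ref{sec-nc}. The positive constants $C,c,\kappa$ may change from line to line.

\section{Preliminaries}\label{sec-prelim}

\subsection{Representation theory}

Give $G$ a bi-invariant metric. Let $\pi$ be an irreducible unitary representation on $H_\pi$. We write $|\pi|$ for the norm of its highest weight, scaled so that $|\pi|\ge2$ when $\pi\ne1$. For $\pi\ne1$ we have the standard bounds
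\[
\|\pi(g)-\pi(h)\|\le C|\pi|\,d(g,h),\qquad c|\pi|\le\dim\pi\le|\pi|^C .
\]
For $L\ge2$ there are at most $L^C$ representations with $|\pi|\le L$. The projection of $E\in C^1(G)$ to those with $|\pi|>L$ has $L^2$ norm at most $C\|E\|_{C^1}/L$. For a complex measure $\nu$ we put $\pi(\nu)=\int\pi\,d\nu$.

\subsection{Measures on semisimple groups}

The first result is a case of \cite[Theorem 6]{Var}.

\begin{Lemma}[Varj\'u]\label{varju}
There are $r_0,c>0$, depending only on $G$, with the following property. If a probability measure $\nu$ satisfies $\|\pi(\nu)\|\le1/2$ for all $\pi\ne1$ with $|\pi|\le r_0$, then $\|\pi(\nu)\|\le1-c(\log|\pi|)^{-2}$ for all $\pi\ne1$.
\end{Lemma}

Write $N(A,\delta)$ for the $\delta$-covering number of a set $A$, and $A^{(\delta)}$ for its $\delta$-neighbourhood. The next result is the product theorem of \cite{HdS}.

\begin{Lemma}[He--de Saxc\'e]\label{hds}
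There is a neighbourhood $U$ of the identity such that for every $\kappa>0$ there is $\eps>0$ for which the following holds for small $\delta$. Let $A\subset U$ satisfy:
\begin{enumerate}
\item $N(A,\delta)\le\delta^{\kappa-\dim G}$;
\item $N(AH/H,\ell)\ge\delta^\eps\ell^{-\kappa}$ for all $\ell\ge\delta$ and all proper closed connected normal subgroups $H$;
\item $A\not\subset H^{(\delta^\eps)}$ for every proper closed connected subgroup $H$.
\end{enumerate}
Then $N(AAA,\delta)\ge\delta^{-\eps}N(A,\delta)$.
\end{Lemma}

We use it through the following consequence, obtained by the method of \cite{BG,BdS}. Let $\mathcal F$ be the finite set of non-trivial irreducible constituents of the exterior algebra of $\mathfrak g_{\mathbb C}$.

\begin{Lemma}\label{flatten}
Let $\nu$ be a symmetric probability measure on $G$ such that
\begin{equation}\label{ncnu}
\nu\{g:|\pi(g)u-u'|\le\delta\}\le C_0\delta^{\kappa_0}
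\end{equation}
for all $\pi\in\mathcal F$, all unit vectors $u,u'\in H_\pi$ and all $\delta>0$. There are $C,\kappa>0$, depending only on $G,C_0,\kappa_0$, such that $\|\pi(\nu')\|\le C|\pi|^{-\kappa}$ whenever $\pi\neq1$, $\nu'$ is a complex measure with $|\nu'|\le\nu$, and $\pi(\nu')$ is self-adjoint.
\end{Lemma}

\begin{proof}
A proper closed connected subgroup $H$ fixes a unit vector in some $\pi\in\mathcal F$. Indeed, if $\mathfrak h$ is an ideal, $H$ fixes the complementary ideal. Otherwise $H$ fixes the line $\bigwedge^{\dim\mathfrak h}\mathfrak h$ pointwise and $G$ does not. Hence
\begin{equation}\label{ncH}
\nu(gH^{(\ell)})\le C\ell^{\kappa_0}\qquad\text{for all }g,\ H\text{ and }\ell>0.
\end{equation}
All convolution powers of $\nu$ inherit \eqref{ncH} with the same constants.

Let $\nu_\delta$ be the convolution of $\nu$ with the uniform density on the $\delta$-ball. We claim that there is $\eps>0$ such that, for small $\delta$ and every symmetric $\nu$ satisfying \eqref{ncH},
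\[
\|\nu_\delta\|_2^2\le\delta^{-1/4}\quad\text{or}\quad\|\nu_\delta*\nu_\delta\|_2\le\delta^\eps\|\nu_\delta\|_2 .
\]
Suppose both inequalities fail. The first part of the proof of \cite[Lemma 2.5]{BdS} consists of a dyadic decomposition and Tao's Balog--Szemer\'edi--Gowers theorem, and is valid in any compact Lie group. It gives a $\delta^{-O(\eps)}$-approximate subgroup $B$ and $x\in G$ with
\[
N(B,\delta)\le\delta^{1/4-\dim G-O(\eps)},\qquad\nu_\delta(xB)\ge\delta^{O(\eps)}.
\]
Put $A=B^2\cap U$. Covering $G$ by boundedly many small balls gives $N(A,\delta)\ge cN(B,\delta)$ and $\nu_\delta(x'A)\ge\delta^{O(\eps)}$ for some $x'$. By the latter and \eqref{ncH}, $A$ satisfies conditions 2 and 3 of Lemma \ref{hds} with $O(\eps)$ in place of $\eps$. Condition 1 holds with exponent $1/8$. But $N(AAA,\delta)\le N(B^6,\delta)\le\delta^{-O(\eps)}N(A,\delta)$, a contradiction for small $\eps$.

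Since $(\nu*\nu)_\delta\le C\nu_\delta*\nu_\delta$ and $\|\nu_\delta\|_2^2\le C\delta^{-\dim G}$, iteration gives $m$, independent of $\delta$, with $\|(\nu^{*m})_\delta\|_2^2\le\delta^{-1/4}$. The same bound holds for $\nu'$, because $|\nu'^{*m}|\le\nu^{*m}$. For large $|\pi|$ take $\delta=|\pi|^{-2}$. Parseval's identity gives $\dim\pi\,\|\pi(\nu')^m\|^2\le C|\pi|^{1/2}$. By self-adjointness, $\|\pi(\nu')\|^{2m}\le C|\pi|^{-1/2}$.
\end{proof}

\subsection{Polynomials}

Let $Q=[-1,1]^d$, with normalized Lebesgue measure $|\cdot|$. Polynomials take values in a fixed finite-dimensional Hilbert space, and $\|p\|$ is the supremum on the cube. For polynomials of degree at most $N$, the Remez inequality \cite{BrGa} states that
\begin{equation}\label{remez}
\|p\|\le C|Z|^{-N}\sup_Z|p|\qquad\text{for measurable }Z\subset Q,
\end{equation}
where $C$ depends on $N$ and $d$.

\begin{Lemma}\label{product}
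Let $0<\eta\le1/2$ and let $Z\subset Q\times Q$ have measure at least $\eta$. Let $p_y,q_x$ be measurable families of polynomials of degree at most $N$ such that $\|p_y\|\le a$ and $|p_y(x)-q_x(y)|\le\eps$ for $(x,y)\in Z$. Then there are a polynomial $P$ of degree at most $2N$ with $\|P\|\le\eta^{-C}a$, and a set $Z'\subset Z$ with $|Z'|\ge\eta^C$, such that
\[
\|p_y-P(\cdot,y)\|+\|q_x-P(x,\cdot)\|\le\eta^{-C}\eps\qquad\text{for }(x,y)\in Z'.
\]
Here $C$ depends only on $N$ and $d$.
\end{Lemma}

\begin{proof}
Let $m$ be the dimension of the space of scalar polynomials of degree at most $N$. By H\"older's inequality, the tuples $(x,y,y_1,\dots,y_m)$ with $(x,y)$ and all $(x,y_i)$ in $Z$ have measure at least $\eta^{m+1}$. By \eqref{remez}, the Vandermonde determinant of $(y_1,\dots,y_m)$ has modulus at least $\eta^C$ outside a set of measure $\eta^{m+1}/2$. We can therefore fix $y_1,\dots,y_m$ whose Lagrange polynomials $l_i$ satisfy $\|l_i\|\le\eta^{-C}$, and such that
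\[
Z_1=\{(x,y)\in Z:(x,y_i)\in Z\text{ for all }i\}
\]
has measure at least $\eta^{m+1}/2$.

Put $P(x,y)=\sum_il_i(y)p_{y_i}(x)$. Since $q_x=\sum_iq_x(y_i)l_i$, we have $\|q_x-P(x,\cdot)\|\le\eta^{-C}\eps$ for $(x,y)\in Z_1$. Hence $|p_y(x)-P(x,y)|\le\eta^{-C}\eps$ on $Z_1$. Let $Z'$ consist of the points of $Z_1$ whose slice at fixed $y$ has measure at least $\eta^{m+1}/4$, and apply \eqref{remez} on each such slice.
\end{proof}

\section{Compact group extensions of contact Anosov flows}\label{sec-geom}

In this section $g_t$ is a contact Anosov flow with contact form $\alpha$, and $\dim M=2d+1$. Stable and unstable leaves are the strong ones unless we call them weak.

\subsection{The dynamical connection}

The stable and unstable foliations of $g_t$ and $f_t$ have uniformly $C^\infty$ leaves and H\"older tangent distributions. Let $\cV=\widehat M\times_\pi H_\pi$, and let $D$ be the dynamical connection on $\cV$. It is unitary and $f_t$-invariant. A section is \emph{parallel} along a weak stable or weak unstable leaf if its $D$-derivative along the leaf vanishes. Parallel unit sections along leaves are uniformly $C^\infty$.

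Fix a smooth connection $\nabla$ on $\cV$ and write $D=\nabla+A$, where $A$ is a H\"older section of $T^*M\otimes\mathrm{End}\,\cV$. Invariance of $D$ means that
\begin{equation}\label{inv}
f_t^*A=A+B_t,\qquad\text{where }B_t=\nabla-f_t^*\nabla\text{ is smooth.}
\end{equation}

\subsection{Boxes}\label{sec-box}

Let $\cD$ be a small smooth disc transverse to the flow, with a smooth trivialization of $\widehat M|_{\cD}$. The weak leaves cut out two foliations of $\cD$, which we again call stable and unstable. Near $z_0\in\cD$ choose affine coordinates in $\R^d\times\R^d$ centred at $z_0$, whose axes are tangent to the unstable and the stable leaf at $z_0$. Let $U_y$ be the unstable leaf through $(0,y)$ and $S_x$ the stable leaf through $(x,0)$, and let $z(x,y)$ be their intersection point. The \emph{box of radius $\ell$} at $z_0$ is $\{z(x,y):x,y\in\ell Q\}$.

We use two standard facts, uniform in $z_0$, which hold for some exponent $\beta\in(0,1]$ with $1/\beta\in\mathbb N$.
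\begin{itemize}
\item Over $2\ell Q$, the leaves $U_y$ and $S_x$ are graphs of uniformly $C^\infty$ functions with slope $O(\ell^\beta)$. In particular, $z(x,y)=(x,y)+O(\ell^{1+\beta})$.
\item In the parameters $(x,y)$, the measure induced by $\mu$ on the box is $J_0(1+O(\ell^\beta))\,dx\,dy$, where $J_0\asymp1$ is a constant. This is absolute continuity of the foliations, with H\"older Jacobians.
\end{itemize}

\subsection{Application to frame flows}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3} assuming Theorem \ref{thm1}}]
The geodesic flow is contact and $SO(n-1)$ is semisimple, so we need only exclude a flat factor. Suppose that $\pi$ gives one, and let $H=\ker\pi$. Then $\widehat M/H$ has a flat connection, so it is trivial over a fibre $S^{n-1}$ of $T^1V$. Over this sphere, $\widehat M$ is the oriented frame bundle of $S^{n-1}$.

If $H$ is finite, then $\pi_{n-2}(G)\to\pi_{n-2}(G/H)$ is an isomorphism. So $S^{n-1}$ is parallelizable, which forces $n\in\{4,8\}$ by the theorem of Bott--Milnor and Kervaire. If $H$ is infinite, then $n=5$ and one of the bundles $\bigwedge^\pm TS^4$ is trivial. But these have Pontryagin numbers $\pm4$.
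\end{proof}

\section{Markov partitions and the symbolic model}\label{sec-symb}

We return to a general hyperbolic flow and recall the model from \cite{Bow,PP} and \cite[\S6]{PZ}. Take a Markov section $\bigcup_iR_i$ of small size, with each rectangle a union of pieces of stable leaves, called \emph{plaques}. The return map is coded by a mixing subshift $\sigma:\Sigma\to\Sigma$, and we identify a sequence with the point it codes. Write $z^-=(z_j)_{j\le0}$ and $z^+=(z_j)_{j\ge0}$. The points with a given future $z^+$ form a plaque. Those with a given past $z^-$ lie on a weak unstable leaf.

Over each $R_i$ choose a section $p$ of $\widehat M$ which is smooth on one unstable piece, and extend it along the stable leaves of $f_t$. Let $r$ be the return time and define $\Theta$ by
\[
f_{r(z)}p(z)=p(\sigma z)\Theta(z).
\]
Then $r$ and $\Theta$ depend only on $z^+$. Put $r_n=\sum_{j<n}r\circ\sigma^j$ and $\Theta_n=(\Theta\circ\sigma^{n-1})\cdots\Theta$.

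The flow $(f_t,\widehat\mu)$ is measurably isomorphic to the suspension under $r$ of the map $\widehat\sigma(z,g)=(\sigma z,\Theta(z)g)$ with the measure $\mu_\varphi\times\mathrm{Haar}$. Here $\mu_\varphi$ is the Gibbs measure of a potential $\varphi(z^+)$, normalized by $\sum_{\sigma x'=x}e^{\varphi(x')}=1$. On each cylinder $\{z_0=i\}$, the measure $\mu_\varphi$ is comparable to the product of its marginals on pasts and futures. We choose $\lambda\in(0,1)$ so that $r,\Theta,p,\varphi$ are Lipschitz for the usual metric $d_\lambda$.

Fix a reference future starting with each symbol. Let $z^\circ$ have the past of $z$ and the reference future, and define
\begin{equation}\label{hol}
\tau(z)=\lim_{n\to\infty}\big(r_n(\sigma^{-n}z)-r_n(\sigma^{-n}z^\circ)\big),\qquad
\vartheta(z)=\lim_{n\to\infty}\Theta_n(\sigma^{-n}z)\Theta_n(\sigma^{-n}z^\circ)^{-1}.
\end{equation}
Both limits converge at the rate $O(\lambda^n)$, and $\tau,\vartheta$ are Lipschitz. By construction, $f_{-\tau(z)}(p(z)\vartheta(z))$ lies on the unstable leaf of $p(z^\circ)$. So, in the trivialization $p$, a function $w(z^+)$ is a section parallel along stable leaves, and a function $\pi(\vartheta(z))v(z^-)$ is a section parallel along weak unstable leaves.

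\begin{Lemma}\label{wm}
If $f_t$ is ergodic then $\widehat\sigma$ is weakly mixing.
\end{Lemma}

\begin{proof}
The map $\widehat\sigma$ is ergodic, so its eigenspaces are one-dimensional. The right action of $G$ preserves each of them and acts on it by a character, which is trivial since $G$ is semisimple. So every eigenfunction comes from the mixing map $\sigma$, and is constant.
\end{proof}

\section{Rates of mixing for the symbolic flow}\label{sec-mix}

In this section $f_t$ is ergodic, $\pi\ne1$, and $s=a+ib$ with $|a|\le1$.

\subsection{Transfer operators and a bilinear form}\label{sec-transfer}

On Lipschitz functions $h:\Sigma^+\to H_\pi$ define
\[
\cL_{s,\pi}h(x)=\sum_{\sigma x'=x}e^{\varphi(x')-sr(x')}\pi(\Theta(x'))h(x').
\]
For $L\ge2$ we use the norm $\|h\|_L=\max\{\|h\|_\infty,L^{-2}|h|_\Lip\}$.

\begin{Definition}
For $m\ge0$ let
\[
\cK_m(s,\pi)=\sup_{v,w}\left|\int\big\langle e^{-s(\tau+r_m)(z)}\pi(\Theta_m(z)\vartheta(z))\,v(z^-),\;w((\sigma^mz)^+)\big\rangle\,d\mu_\varphi(z)\right|,
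\]
the supremum being over measurable $H_\pi$-valued functions with $|v|,|w|\le1$.
\end{Definition}

\begin{Lemma}\label{reduce}
Fix $m$. There is $C$ such that for every $L\ge2$ there is $1\le N\le C\log L$ with
\[
\|\cL_{s,\pi}^N\|_L\le L^{C|a|}\big(\cK_m(s,\pi)+C/L\big)\qquad\text{whenever }|b|,|\pi|\le L.
\]
Moreover $\|\cL_{s,\pi}^n\|_L\le Ce^{C|a|n}$ for all $n$.
\end{Lemma}

\begin{proof}
Write $\cL=\cL_{s,\pi}$ and let $\|h\|_L\le1$. Comparing inverse branches gives the usual Lasota--Yorke inequalities
\begin{equation}\label{LY}
\|\cL^nh\|_\infty\le e^{C|a|n},\qquad|\cL^nh|_\Lip\le Ce^{C|a|n}(L+\lambda^nL^2),
\end{equation}
which imply the last assertion. Put
\[
v_n(z)=\big(e^{-sr_n}\pi(\Theta_n)h\big)(\sigma^{-n}z).
\]
Then $\cL^{n+m}h((\sigma^mz)^+)$ is the conditional expectation of $e^{-sr_m}\pi(\Theta_m)v_n$ given $(\sigma^mz)^+$. By \eqref{hol},
\[
\big|v_n(z)-e^{-s\tau(z)}\pi(\vartheta(z))v_n(z^\circ)\big|\le Ce^{C|a|n}\lambda^nL^2 .
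\]
The vector $v_n(z^\circ)$ depends only on $z^-$ and has norm at most $e^{C|a|n}$. By duality, $h'=\cL^{n+m}h$ satisfies
\[
\|h'\|_{L^1}\le e^{C|a|n}\big(\cK_m(s,\pi)+C\lambda^nL^2\big).
\]
The untwisted operator $\cL_{0,1}$ has a spectral gap \cite{PP}. So for some $\lambda_1<1$,
\[
|\cL^nh'|\le e^{C|a|n}\cL_{0,1}^n|h'|\le e^{C|a|n}\big(\|h'\|_{L^1}+C\lambda_1^n(\|h'\|_\infty+|h'|_\Lip)\big).
\]
Take $n$ to be a large multiple of $\log L$, and $N=2n+m$. This bounds $\|\cL^Nh\|_\infty$, and \eqref{LY} bounds $L^{-2}|\cL^Nh|_\Lip$.
\end{proof}

\subsection{A Dolgopyat type estimate}

The next two propositions are proved in \S\ref{sec-general} and \S\ref{sec-poly}.

\begin{Proposition}\label{propA}
There are $m$ and $c>0$ such that $\cK_m(ib,\pi)\le1-c(\log|\pi|)^{-2}$ for all $b\in\R$ and $\pi\ne1$.
\end{Proposition}

\begin{Proposition}\label{propB}
Under the hypotheses of Theorem \ref{thm1}, there are $C,\kappa>0$ such that $\cK_0(s,\pi)\le C(|b|+|\pi|)^{-\kappa}$ for all $|a|\le1$, $b\in\R$ and $\pi\ne1$.
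\end{Proposition}

\begin{Corollary}\label{resolvent}
For a small $c>0$, put $a_L=c(\log L)^{-3}$ in general, and $a_L=c$ under the hypotheses of Theorem \ref{thm1}. If $L$ is large, $|a|\le a_L$ and $|b|,|\pi|\le L$, then $I-\cL_{s,\pi}$ is invertible on Lipschitz functions, and its inverse has norm at most $L^C$.
\end{Corollary}

\begin{proof}
We use $(I-\cL)^{-1}=(I-\cL^N)^{-1}\sum_{n<N}\cL^n$. Since $\cK_m(s,\pi)\le\cK_m(ib,\pi)+C|a|$, Lemma \ref{reduce} and Proposition \ref{propA} give $\|\cL^N_{s,\pi}\|_L\le1-c'(\log L)^{-2}$ when $|a|\le c(\log L)^{-3}$. This proves the general case.

Under the hypotheses of Theorem \ref{thm1}, put $B=|b|+|\pi|$. Lemma \ref{reduce}, with $m=0$ and $B$ in place of $L$, and Proposition \ref{propB} give
\[
\|\cL_{s,\pi}^N\|_B\le CB^{C|a|}(B^{-\kappa}+B^{-1}).
\]
This is at most $1/2$ if $|a|\le c$ and $B\ge B_0$. For $B<B_0$, apply the general case with one fixed large $L$, and decrease $c$.
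\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $\|E\|_{C^1},\|F\|_{C^1}\le1$ and put $\rho^\perp=\rho_{E,F}-\rho_{E_0,F_0}$. This is the correlation function of $E-E_0$ and $F-F_0$, and it is uniformly Lipschitz in $t$. We show that for large $L$,
\begin{equation}\label{master}
|\rho^\perp(t)|\le CL^{-c}+L^Ce^{-a_Lt},\qquad1\le t\le L.
\end{equation}

Let $T=\log L$. Composing both observables with $f_T$ does not change $\rho^\perp$. In the symbolic model, $E\circ f_T$ is the function $E(f_{T+u}(p(z)g))$ of $(z,g,u)$. Replace the past of $z$ by a fixed past depending only on $z_0$. By contraction of stable leaves this changes the function by $O(L^{-c})$. The result depends only on $(z^+,g,u)$ and has Lipschitz constant at most $L^C$ in $z^+$. Do the same for $F$, and then project both functions in $L^2(G)$ to the representations $\pi\ne1$ with $|\pi|\le L$. As $f_T$ is isometric on fibres, the new correlation function $\rho'$ satisfies $|\rho'-\rho^\perp|\le CL^{-c}$ on $[0,\infty)$.

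Decompose under the left regular representation. Then $\rho'$ is a sum of at most $L^C$ correlation functions of pairs $E',F'$ of $H_\pi$-valued functions of $(x,u)$, with $x\in\Sigma^+$. Put $E'_s(x)=\int_0^{r(x)}e^{-su}E'(x,u)\,du$, and define $F'_s$ likewise. These have Lipschitz norm at most $L^C$ for $|a|\le1$. Splitting according to the number of returns, the Laplace transform of one summand is, for $a>0$,
\[
J(s)+\frac1{\int r\,d\mu_\varphi}\sum_{n\ge1}\int\big\langle E'_s,\;\cL_{\bar s,\pi}^nF'_{-\bar s}\big\rangle\,d\mu_\varphi .
\]
The term $J$ accounts for orbits with no return. It is entire and uniformly bounded for $|a|\le1$. By Corollary \ref{resolvent}, the Laplace transform $\widehat{\rho'}$ extends holomorphically to the rectangle $|a|\le a_L$, $|b|\le L$, and is bounded there by $L^C$.

Extend $\rho'$ by zero to $t<0$, and let $\mathcal G$ be the centred Gaussian density of variance $2/L$. For $t\ge1$ we have $|\rho'*\mathcal G(t)-\rho^\perp(t)|\le CL^{-c}$, and
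\[
\rho'*\mathcal G(t)=\frac1{2\pi i}\int_{\operatorname{Re}s=a_L}e^{st+s^2/L}\,\widehat{\rho'}(s)\,ds .
\]
On this line $|\widehat{\rho'}|\le C/a_L$. Move the segment $|b|\le L$ to $\operatorname{Re}s=-a_L$, where it contributes at most $L^Ce^{-a_Lt}$. The horizontal segments and the tails contribute at most $L^Ce^{a_Lt-L}$. This is $O(1/L)$, because $t\le L$ and we may assume $a_L\le1/2$. This proves \eqref{master}.

For large $t$, take $L=\exp(\eps t^{1/4})$ in the general case, and $L=e^{\eps t}$ under the hypotheses of Theorem \ref{thm1}, with $\eps$ small. We obtain $|\rho^\perp(t)|\le Ce^{-ct^{1/4}}$ and $|\rho^\perp(t)|\le Ce^{-ct}$ respectively. Mollifying at a scale equal to a small power of these bounds extends them to $C^\gamma$ functions, with a smaller $c$. This proves Theorem \ref{thm2}. For a contact Anosov flow and H\"older functions, $\rho_{E_0,F_0}$ decays exponentially by Liverani's theorem \cite{Liv}, and Theorem \ref{thm1} follows.\qed

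\subsection{Proof of Proposition \ref{propA}}\label{sec-general}

Fix a small $\eps_0>0$, depending only on $G$, and then a large $j$. Fix an admissible word $\mathbf p$ of length $j$ starting with the symbol $1$. Weak mixing (Lemma \ref{wm}) connects finitely many pairs of open sets at a common time. So there is $m>j$ with the following property: for every admissible word $\mathbf q$ of length $j$, the values of $\Theta_m$ on $[\mathbf p]\cap\sigma^{-m}[\mathbf q]$ are $\eps_0$-dense in $G$.

Write a point with $z_0=z_m=1$ as $z=(y,\mathbf a,x)$, where $y=z^-$, $x=(\sigma^mz)^+$, and $\mathbf a$ is the word in between. Put
\[
k(y,\mathbf a,x)=\big((\tau+r_m)(z),\;\Theta_m(z)\vartheta(z)\big)\in\R\times G .
\]
For fixed $y$, the function $\vartheta$ varies by $O(\lambda^j)$ on $[\mathbf p]$. Changing the coordinates of index at least $m+j$ changes $\Theta_m$ by $O(\lambda^j)$. So for \emph{every} $(y,x)$, the $G$-components of the finitely many elements $k(y,\mathbf a,x)$ are $2\eps_0$-dense.

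Let $\pi_b(t,g)=e^{-ibt}\pi(g)$, and suppose that $\cK_m(ib,\pi)>1-\eps$ with $\eps$ small. Multiplying $w$ by a phase, we find $v,w$ such that
\[
\int\big|\pi_b(\tau+r_m,\Theta_m\vartheta)v-w\big|^2\,d\mu_\varphi\le2\eps,\qquad\int(1-|v|)\,d\mu_\varphi\le\eps .
\]
On $\{z_0=z_m=1\}$ the measure $\mu_\varphi$ is comparable to a product of measures in $y$, $\mathbf a$ and $x$, with constants depending on $m$. Hence there is $(y,x)$ with $|v(y)|\ge1/2$ and
\[
|\pi_b(k(y,\mathbf a,x))v(y)-w(x)|\le C\sqrt\eps\qquad\text{for all }\mathbf a .
\]
Therefore the elements $k(y,\mathbf a',x)^{-1}k(y,\mathbf a,x)$, and also their commutators, move the unit vector $u=v(y)/|v(y)|$ by at most $C\sqrt\eps$.

These commutators have zero $\R$-component. By Got\^o's theorem every element of $G$ is a commutator, so they form an $8\eps_0$-dense finite subset of $G$. Push Haar measure to this set by a nearest point map, and call the result $\nu$. For $\eps_0$ small, $\nu$ satisfies the hypothesis of Lemma \ref{varju}. Thus
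\[
1-c(\log|\pi|)^{-2}\ge\operatorname{Re}\langle\pi(\nu)u,u\rangle=1-\tfrac12\int|\pi(g)u-u|^2\,d\nu\ge1-C\eps .
\]
So $\eps\ge c(\log|\pi|)^{-2}$, as required.\qed

\subsection{Proof of Proposition \ref{propB}}\label{sec-poly}

We now assume the hypotheses of Theorem \ref{thm1}. The following estimate is proved in \S\ref{sec-nc}.

\begin{Proposition}\label{propC}
For each $\pi\ne1$ there are $C,\kappa>0$ such that, for all measurable functions $v,w$ with values in the unit sphere of $H_\pi$ and all $\delta>0$,
\[
\mu_\varphi\{z:|\pi(\vartheta(z))v(z^-)-w(z^+)|\le\delta\}\le C\delta^\kappa .
\]
\end{Proposition}

It suffices to bound the contribution $I$ of one rectangle $R_i$ to $\cK_0(s,\pi)$. We give two bounds.

\medskip\noindent\emph{Decay in $\pi$.}
Write $z=(x,y)$, with $x$ the future and $y$ the past, and let $dx,dy$ be the normalized marginals on $R_i$. Then
\[
I=\iint\langle k(x,y)\pi(\vartheta(x,y))v(y),w(x)\rangle\,dx\,dy,
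\]
where $k$ is a scalar function bounded uniformly in $s$. Put
\[
T_{y',y}=\int\overline{k(x,y')}\,k(x,y)\,\pi\big(\vartheta(x,y')^{-1}\vartheta(x,y)\big)\,dx .
\]
By Cauchy--Schwarz, $|I|^2\le\iint\langle T_{y',y}v(y),v(y')\rangle\,dy\,dy'$. So for some $y'$ we have $|I|^2\le\int|T_{y',y}^*v(y')|\,dy$, and hence
\[
|I|^4\le\Big\|\int T_{y',y}T_{y',y}^*\,dy\Big\|.
\]
The operator on the right is self-adjoint. It equals $\pi(\nu')$ for a complex measure with $|\nu'|\le C\nu$, where $\nu$ is the law of
\[
g=\vartheta(x,y')^{-1}\vartheta(x,y)\vartheta(x',y)^{-1}\vartheta(x',y')
\]
for independent $x,x',y$. Exchanging $x$ and $x'$ shows that $\nu$ is symmetric. Let $\pi'\in\mathcal F$, and fix $x'$ and unit vectors $u,u'$. Then
\[
|\pi'(g)u-u'|=|\pi'(\vartheta(x,y))v'(y)-w'(x)|,
\]
where $v'(y)=\pi'(\vartheta(x',y)^{-1}\vartheta(x',y'))u$ and $w'(x)=\pi'(\vartheta(x,y'))u'$. So Proposition \ref{propC} gives \eqref{ncnu}, uniformly in $y'$. By Lemma \ref{flatten},
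\begin{equation}\label{decpi}
|I|\le C|\pi|^{-\kappa}\qquad\text{uniformly in }s.
\end{equation}

\medskip\noindent\emph{Decay in $b$.}
Let $|b|$ be large and define $\ell$ by $|b|=\ell^{-2-\beta/2}$. Project $R_i$ along the flow to a smooth transversal $\cD$. The functions $\pi(\vartheta)v$ and $w$ become sections which are parallel along the unstable and the stable leaves of $\cD$ respectively. We set them equal to zero on leaves which miss the rectangle. Take a smooth partition of unity at scale $\ell$, supported in $O(\ell^{-2d})$ boxes of radius $\ell$. Consider one box, with its parameters $(x,y)$ and its cutoff $\psi$.

Let $t(z)$ be the flow time from $z\in\cD$ to $R_i$. The form $\alpha$ vanishes on stable and unstable leaves in $M$. So $dt=-\alpha|_\cD$ along the stable leaves of $\cD$, and $d(t-\tau)=-\alpha|_\cD$ along the unstable leaves. Up to bounded functions of $x$ alone and of $y$ alone, $\tau(z(x,y))$ is therefore
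\[
\int_{(0,y)}^{z(x,y)}\alpha-\int_{(x,0)}^{z(x,y)}\alpha ,
\]
the integrals being along $U_y$ and $S_x$. Write $\alpha|_\cD=d\phi+\frac12\omega(z,dz)+O(|z|^2)$, where $\omega$ is $d\alpha$ at the centre. The exact part contributes $\phi(x,0)-\phi(0,y)$. Since the leaves have slope $O(\ell^\beta)$,
\[
\tau(z(x,y))=\tau_1(x)+\tau_2(y)+\omega((0,y),(x,0))+O(\ell^{2+\beta}),
\]
with $\tau_1,\tau_2$ bounded. The bilinear form here is uniformly non-degenerate, because the two axes are transverse Lagrangian subspaces.

In the smooth trivialization, each parallel section varies by $O(|\pi|\ell)$ along its leaf in the box. Also $\psi(z(x,y))=\psi(x,y)+O(\ell^\beta)$. Up to an error $O(\ell^{2d}(\ell^\beta+|\pi|\ell+|b|\ell^{2+\beta}))$, the box thus contributes
\[
\iint\psi(x,y)\,e^{-ib\omega((0,y),(x,0))}\langle v_1(y),w_1(x)\rangle\,dx\,dy,
\]
where $v_1,w_1$ are bounded and supported in $\ell Q$. The Fourier transform of $\psi$ has bounded $L^1$ norm, so we may separate the variables in $\psi$. Plancherel's theorem then bounds the integral by $C|b|^{-d/2}\ell^d=C\ell^{2d}\ell^{\beta d/4}$. Summing over the boxes,
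\begin{equation}\label{decb}
|I|\le C(\ell^{\beta/4}+|\pi|\ell).
\end{equation}
Note that $\ell\le|b|^{-2/5}$. The proposition follows from \eqref{decb} when $|\pi|\le|b|^{1/5}$, and from \eqref{decpi} otherwise.\qed

\section{Non-concentration of the holonomy}\label{sec-nc}

It remains to prove Proposition \ref{propC}. We keep the hypotheses of Theorem \ref{thm1} and fix $\pi\ne1$, with bundle $\cV$. Constants may now depend on $\pi$.

\subsection{Rough and smooth connections}

There are $\chi_0,\chi_1>0$, independent of $j$, such that for $t\ge0$:
\begin{itemize}
\item the derivatives of orders $1,\dots,j$ of $g_t$ along stable leaves are $O_j(e^{-\chi_0t})$;
\item the pull-back maps $(T^*M\otimes\cV)_{g_tz}\to(T^*M\otimes\cV)_z$ have $C^j$ norm $O_j(e^{\chi_1t})$ along stable leaves.
\end{itemize}
The first is the standard estimate for compositions of contractions. The second follows from it by writing the map as a product of time-one maps and using Leibniz's rule. We choose $\chi_0,\chi_1$ to serve for the reversed flow too, and fix an integer $k\ge6$ with $k\chi_0>\chi_1$.

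\begin{Definition}
We call $\cV$ \emph{$s$-rough} if there is no non-zero parallel section $v$, on an open subset of a stable leaf, such that $Av$ is a $C^k$ section of $T^*M\otimes\cV$ over that subset. We define \emph{$u$-rough} in the same way using unstable leaves.
\end{Definition}

Let $W_R(z)$ be the ball of a fixed small radius $R$ in the stable leaf of $z$. We may assume that the plaques have diameter less than $R/2$. Write $\|\cdot\|_{j,z}$ for the $C^j$ norm on $W_R(z)$, and $J^j$ for the $j$-jet along the leaf.

A \emph{pair} $(v,\xi)$ on $W_R(z)$ consists of a parallel unit section $v$ of $\cV$ and a section $\xi$ of $T^*M\otimes\cV$. If $t$ is large and $g_tz'\in W_{R/2}(z)$, its \emph{transform} is the pair on $W_R(z')$ given by
\[
v'=f_t^*v,\qquad\xi'=f_t^*\xi+B_tv'.
\]
By \eqref{inv},
\begin{equation}\label{transform}
\xi'+Av'=f_t^*(\xi+Av).
\end{equation}

\begin{Lemma}\label{contract}
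There is $T$ such that for every $T'\ge T$ there is $C$ for which
\[
\|\xi'\|_{j,z'}\le\tfrac14\|\xi\|_{j,z}+C\big(1+|J^{j-1}\xi(g_tz')|\big)
\]
whenever $T\le t\le T'$ and $j\in\{k,k+1\}$.
\end{Lemma}

\begin{proof}
Split $\xi$ into its Taylor polynomial of degree $j-1$ at $g_tz'$ and a remainder. The polynomial and $B_tv'$ give the last term. The set $g_tW_R(z')$ has diameter $O(e^{-\chi_0t})$, so on it the $i$-th derivatives of the remainder are $O(e^{-(j-i)\chi_0t}\|\xi\|_{j,z})$. In the chain rule, each such derivative is multiplied by $i$ derivatives of $g_t$. So the pull-back of the remainder has $C^j$ norm $O(e^{(\chi_1-j\chi_0)t}\|\xi\|_{j,z})$, with a constant independent of $t$. Now take $T$ large.
\end{proof}

\begin{Lemma}\label{smooth}
If $\cV$ is neither $s$-rough nor $u$-rough, then $A$ is $C^3$.
\end{Lemma}

\begin{proof}
Let $v$ be a parallel unit section on an open piece of a stable leaf, with $Av$ of class $C^k$. By ergodicity, some point of $\widehat M$ has a dense backward orbit. So does every point of its weak unstable leaf, and every right translate of such a point. Weak unstable leaves are dense in $M$. Hence our piece contains a point $z$ all of whose lifts have dense backward orbits. Write $v(z)=[p_0,u]$ with $p_0\in\widehat M$ and $u\in H_\pi$.

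Put $v_t=f_t^*v$ and $\xi_t=-Av_t$. For large $t$ these are defined and $C^k$ on $W_R(g_{-t}z)$, and by \eqref{transform} they are transforms of one another. We have $|\xi_t|\le\|A\|_\infty$, and for every $\eps>0$ the interpolation inequality
\[
\|\xi\|_{C^{k-1}}\le\eps\|\xi\|_{C^k}+C_\eps\|\xi\|_{C^0}.
\]
Lemma \ref{contract} then gives $\|\xi_{t+T}\|_{C^k}\le\frac12\|\xi_t\|_{C^k}+C$. So $\|\xi_t\|_{C^k}$ stays bounded as $t\to\infty$.

The section $v_t$ passes through $[f_{-t}p_0,u]$. Let $p\in\widehat M$ be arbitrary and let $\tilde v$ be the parallel section through $[p,u]$. By density and the Arzel\`a--Ascoli theorem, $A\tilde v$ is $C^{k-1,1}$ on the local stable leaf, uniformly in $p$. Since $\pi$ is irreducible, there are $g_1,\dots,g_q$ such that the vectors $\pi(g_i)u$ form a basis. Using the points $pg_i$, we see that $A$ is uniformly $C^{k-1,1}$ along stable leaves. By \eqref{inv} the same holds along weak stable leaves. Reversing time, it holds along unstable leaves.

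Journ\'e's lemma \cite{Jou} states that a function which is uniformly $C^{j+1/2}$ along two transverse continuous foliations with uniformly smooth leaves is $C^{j+1/2}$. We apply it with $j=3$.
\end{proof}

\begin{Lemma}\label{curv}
Suppose that $A$ is $C^3$, and let $\Omega$ be the curvature of $D$. Put $\omega_*(z)=\min|\Omega_zu|$, the minimum being over unit vectors $u\in\cV_z$. Then $\mu\{\omega_*\le\delta\}\le C\delta^\kappa$ for all $\delta>0$.
\end{Lemma}

\begin{proof}
The form $\Omega$ is continuous and $f_t$-invariant. Let $p_0$, lying over $z$, have a dense orbit. If $\Omega_z[p_0,u]=0$ for some $u\ne0$, then $\Omega[p,u]=0$ for all $p\in\widehat M$. By irreducibility $\Omega\equiv0$, which is a flat factor. So $\omega_*(z)>0$, and $\omega_*\ge c$ on a non-empty open set $O$.

Invariance gives $\omega_*(g_tz)\le Ce^{Ct}\omega_*(z)$ for $t\ge0$. Hence, for small $\delta$, a point with $\omega_*\le\delta$ avoids $O$ for a time $c\log(1/\delta)$. By the Gibbs property, the measure of the set of points avoiding $O$ for time $t$ decays exponentially in $t$.
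\end{proof}

\subsection{A sublevel estimate in the rough case}

\begin{Lemma}\label{sublevel}
Suppose that $\cV$ is $s$-rough. There are $C,\kappa>0$ such that, for every $z$, every parallel unit section $v$ on the stable leaf of $z$, every smooth section $\xi$ of $T^*M\otimes\cV$ on $M$, and every $\delta>0$,
\[
\Leb\{y\in W_R(z):|\xi+Av|(y)\le\delta\}\le C(1+\|\xi\|_{C^{k+1}})^C\delta^\kappa .
\]
\end{Lemma}

\begin{proof}
The ball $W_R(z)$ is covered by boundedly many images of plaques under $g_t$, with $t$ bounded. So it suffices to prove the estimate on a plaque.

Fix $n_0$ with $n_0\min r\ge T$ and put $T'=n_0\max r$. Specifying $n_0$ past symbols divides a plaque $\Pi$ into sets $g_t\Pi'$, where $\Pi'$ is a plaque and $T\le t\le T'$. We call these sets the \emph{children} of $\Pi$. They overlap in null sets. Iterating gives descendants of every generation, whose diameters tend uniformly to zero. By bounded distortion, a descendant $m$ generations below a given one occupies a proportion at least $c_m>0$ of it.

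Choose a base point $z$ in each plaque. To a pair $(v,\xi)$ on $W_R(z)$ attach the size $\mathcal M=1+\|\xi\|_{k+1,z}$. Each child carries the transformed pair on $\Pi'$, of size $\mathcal M'$. By Lemma \ref{contract}, $\mathcal M'\le C_1\mathcal M$.

\smallskip\noindent\emph{Claim. There are $m$ and $\eps>0$ such that every plaque and every pair satisfy at least one of the following:
\begin{enumerate}
\item[(a)] $|\xi+Av|>\eps$ on some descendant of generation $m$;
\item[(b)] $\mathcal M'\le\mathcal M/2$ for every child.
\end{enumerate}}

Suppose that both fail for plaques $\Pi_n\ni z_n$ and pairs $(v_n,\xi_n)$ of size $\mathcal M_n$, with $m=n$ and $\eps=1/n$. Pass to a subsequence such that the $\Pi_n$ lie in one rectangle and converge to a plaque $\Pi$, and
\[
v_n\to v,\qquad\xi_n/\mathcal M_n\to\xi\ \text{ in }C^k,\qquad1/\mathcal M_n\to\theta .
\]
Here we use charts on the leaves which depend continuously on the base point. Since (a) fails, $\xi+\theta Av=0$ on $\Pi$. If $\theta>0$, then $Av$ is $C^k$ on the interior of $\Pi$, contradicting roughness. So $\theta=0$ and $\xi=0$ on $\Pi$. A plaque is the closure of its interior in the leaf, so $J^k\xi=0$ on $\Pi$. Thus $\mathcal M_n\to\infty$ and $\sup_{\Pi_n}|J^k\xi_n|=o(\mathcal M_n)$. Lemma \ref{contract} with $j=k+1$ now gives (b) for large $n$. This contradiction proves the claim.

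\smallskip
Let $Z$ be the set where $|\xi+Av|\le\delta$ in the initial plaque, and let $\mathcal M_0$ be the initial size. By \eqref{transform}, the transformed pairs of generation $i$ satisfy $|\xi_i+Av_i|\le C_2^i\delta$ at the points corresponding to $Z$, for some $C_2>1$. We may assume $\delta\le\eps$. Let $n$ be the largest integer with $C_2^n\delta\le\eps$.

Call a descendant of generation less than $n$ \emph{porous} if its pair satisfies (a). It then has a descendant, $m$ generations further down, which is disjoint from $Z$. Suppose that a point has $h$ porous ancestors among the first $n$ generations. Sizes are at least $1$, so the claim gives
\[
1\le C_1^h\,2^{-(n-h)}\mathcal M_0,\qquad\text{and hence}\qquad h\ge h_0:=\frac{n\log2-\log\mathcal M_0}{\log(2C_1)}.
\]
At least $h_0/m$ of these ancestors have generations in a single residue class modulo $m$. Fix a class, and reveal the ancestors of a Lebesgue random point $m$ generations at a time. At each porous ancestor, the point falls into a descendant disjoint from $Z$ with conditional probability at least $c_m$. Summing over the classes,
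\[
\Leb(Z)\le Cm(1-c_m)^{h_0/m}\le C\mathcal M_0^C\delta^\kappa .\qedhere
\]
\end{proof}

\subsection{Approximation by a polynomial section}

We use the boxes of \S\ref{sec-box}. The smooth trivialization identifies sections over $\cD$ with $H_\pi$-valued functions.

\begin{Lemma}\label{approx}
For each integer $K\ge2$ there are $N,C$ such that the following holds for small $\ell$ and $0<\eta\le1/2$. In a box of radius $\ell$, let $v_y$ and $w_x$ be measurable families of parallel unit sections on $U_y$ and $S_x$. Suppose that $|v_y-w_x|\le\ell^K$ at $z(x,y)$ for all $(x,y)$ in a set $Z$ of relative measure at least $\eta$. Then there are a polynomial $P$ of degree at most $N$, bounded by $\eta^{-C}$ on $2\ell Q\times2\ell Q$, and a set $Z'\subset Z$ of relative measure at least $\eta^C$, such that at $z(x,y)$, for $(x,y)\in Z'$,
\[
|P-v_y|+|P-w_x|\le\eta^{-C}\ell^K,\qquad|DP|\le\eta^{-C}\ell^{K-1}.
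\]
\end{Lemma}

\begin{proof}
Rescale the coordinates by $1/\ell$, and regard $v_y,w_x$ as functions of the graph parameters of their leaves. Let $p_y,q_x$ be their Taylor polynomials of degree $K$. Let $Y_y,X_x$ be the Taylor polynomials of degree $K$ of the functions whose graphs are $U_y,S_x$. All four remainders are $O(\ell^K)$ in $C^1(2Q)$. Moreover,
\begin{equation}\label{nearprod}
\|Y_y-y\|+\|X_x-x\|+|z(x,y)-(x,y)|\le C\ell^\beta .
\end{equation}
For $0\le j\le K/\beta$ we construct a polynomial $P_j$ of bounded degree with $\|P_j\|\le\eta^{-C_j}$, and a set $Z_j\subset Z$ with $|Z_j|\ge\eta^{C_j}$, such that
\[
p^j_y=p_y-P_j(\cdot,Y_y(\cdot)),\qquad q^j_x=q_x-P_j(X_x(\cdot),\cdot)
\]
satisfy $\|p_y^j\|+\|q_x^j\|\le\eta^{-C_j}\ell^{j\beta}$ for $(x,y)\in Z_j$. Start with $P_0=0$ and $Z_0=Z$.

Suppose that $P_j$ has been constructed, with $j<K/\beta$. Let $(x,y)\in Z_j$ and write $z(x,y)=(z^u,z^s)$. Up to errors $\eta^{-C}\ell^K$, the vectors $p^j_y(z^u)$ and $q^j_x(z^s)$ are the values of $v_y-P_j$ and $w_x-P_j$ at $z(x,y)$. So they differ by at most $\eta^{-C}\ell^K$. By \eqref{nearprod} and the bound on the norms,
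\[
|p_y^j(x)-q_x^j(y)|\le\eta^{-C}\ell^{(j+1)\beta}\qquad\text{on }Z_j .
\]
Lemma \ref{product} gives a polynomial $P'$ with $\|P'\|\le\eta^{-C}\ell^{j\beta}$, and a set $Z_{j+1}\subset Z_j$ of measure at least $\eta^C$ on which
\[
\|p_y^j-P'(\cdot,y)\|+\|q_x^j-P'(x,\cdot)\|\le\eta^{-C}\ell^{(j+1)\beta}.
\]
By \eqref{nearprod}, replacing $P'(\cdot,y)$ by $P'(\cdot,Y_y(\cdot))$ and $P'(x,\cdot)$ by $P'(X_x(\cdot),\cdot)$ makes an error of the same order. So $P_{j+1}=P_j+P'$ completes the induction. The degrees grow, but remain bounded in terms of $K$.

Take $P=P_{K/\beta}$ and $Z'=Z_{K/\beta}$. For $(x,y)\in Z'$, the functions $P-v_y$ on $U_y$ and $P-w_x$ on $S_x$ have rescaled $C^1$ norm at most $\eta^{-C}\ell^K$. The sections $v_y,w_x$ are parallel and the two leaves are uniformly transverse. Undoing the rescaling gives the bound on $DP$.
\end{proof}

\subsection{Proof of Proposition \ref{propC}}

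Work on one rectangle, projected to a transversal $\cD$. As in \S\ref{sec-poly}, $\pi(\vartheta)v$ and $w$ give parallel unit sections along the unstable and stable leaves which meet it. Let $K\ge5$ be a large integer to be fixed below, and define $\ell$ by $\delta=\ell^K$. We may assume that $\ell$ is small. Put $\eta=\ell^{\kappa_1}$, where $\kappa_1>0$ is chosen after $K$ so that each of the finitely many factors $\eta^{-C}$ below is at most $\ell^{-1}$.

Cover the rectangle by boxes of radius $\ell$ with bounded overlap. Call a box \emph{bad} if the set in the proposition has relative measure at least $\eta$ in it. The other boxes contribute $O(\eta)$, so it suffices to show that the bad boxes have total measure $O(\ell^\kappa)$. In a bad box, Lemma \ref{approx} gives $P$ and a set $Z'$ of relative measure at least $\eta^C\ge\ell$ on which
\begin{equation}\label{almost}
|P-v_y|+|P-w_x|\le\ell^{K-1},\qquad|DP|\le\ell^{K-2}.
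\end{equation}

\medskip\noindent\emph{Case 1: $\cV$ is $s$-rough.}
Extend $P$ to a flow box so that it is $f_t$-invariant. Its $D$-derivative in the flow direction is then zero. Multiply it by a cutoff at scale $\ell$ which equals $1$ within distance $C\ell$ of the centre of the box. This gives a smooth section $\widetilde P$ on $M$, and $\xi=\nabla\widetilde P$ satisfies $\|\xi\|_{C^{k+1}}\le C\ell^{-k-3}$.

By Fubini's theorem and absolute continuity, some leaf $S_x$ meets $z(Z')$ in a set of leaf measure at least $c\ell^{d+1}$. Slide this set along the flow to the stable leaf of $M$ through one of its points. This takes time $O(\ell)$. On the image, \eqref{almost} gives
\[
|\xi+Aw_x|\le|D\widetilde P|+\|A\|_\infty|\widetilde P-w_x|\le C\ell^{K-2}.
\]
Lemma \ref{sublevel} yields
\[
c\ell^{d+1}\le C\ell^{-C(k+3)+\kappa(K-2)},
\]
where the exponents $C$ and $\kappa$ do not depend on $K$. Fix $K$ so large that this fails for small $\ell$. Then there are no bad boxes.

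\medskip\noindent\emph{Case 2: $\cV$ is $u$-rough.}
The reversed flow has the same dynamical connection. Apply Lemma \ref{sublevel} to it, and argue as in Case 1 with $U_y$ and $v_y$.

\medskip\noindent\emph{Case 3: $\cV$ is neither.}
Take $K=5$. By Lemma \ref{smooth}, $D=d+\cA$ on $\cD$ with $\cA$ of class $C^3$. Let $\cA_2$ be the Taylor polynomial of $\cA$ of degree two at the centre of a bad box. On $z(Z')$ we have $1/2\le|P|\le2$, so by \eqref{almost} the polynomial one-form $\Xi=dP+\cA_2P$ is $O(\ell^3)$ there. By \eqref{remez}, throughout the box $\Xi$ is $O(\eta^{-C}\ell^3)$ and its first derivatives are $O(\eta^{-C}\ell^2)$. Now
\[
d\Xi+\cA_2\wedge\Xi=(d\cA_2+\cA_2\wedge\cA_2)P,
\]
and the bracket differs from $\Omega|_\cD$ by $O(\ell^2)$. Hence $|\Omega|_\cD\,P|\le C\ell$ on $z(Z')$.

The generator of $f_t$ is horizontal and preserves the connection, so its contraction with $\Omega$ vanishes. Therefore $\omega_*\le C\ell$ on $z(Z')$. As $\omega_*$ is Lipschitz, the same bound holds on the whole box, and on its images under $g_t$ for $|t|\le1$. By Lemma \ref{curv}, the bad boxes have total measure $O(\ell^\kappa)$.

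This proves Proposition \ref{propC}, and completes the proofs of Theorems \ref{thm1} and \ref{thm3}.\qed

\end{document}
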